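\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}

\begin{document}
\title[Collapse of sub-Riemannian volume]{Horizontal quasiconvexity and
the collapse of sub-Riemannian volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonnegative horizontally quasiconvex function on the
Heisenberg group $\HH^n$ which vanishes on the matrices of rank at most $n$
vanishes identically. It is enough that it vanish on the matrices whose rows
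Poisson commute, and the number $n$ cannot be lowered. We deduce that on a
closed manifold every equiregular sub-Riemannian distance which is not
Riemannian is a uniform limit of sub-Riemannian distances, with the same
distribution, whose volumes tend to zero. In particular Gromov's systolic
inequality fails for every such distribution. On a contact manifold it fails
even among the metrics compatible with a contact form.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the question whether the volume of a
sub-Riemannian manifold controls its size. In Riemannian geometry it does.
If $M$ is a closed essential manifold, for instance an aspherical one, the
systolic inequality of Gromov~\cite{GromovFilling} states that
\begin{equation}\label{eq:gromov}
\sys(g)^{\dim M}\le C\,\vol(g)
\end{equation}
for every Riemannian metric $g$ on $M$. Here $\sys(g)$ is the least length of
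a non-contractible loop. The Urysohn width obeys a bound of the same
form~\cite{Guth}, and the volume is lower semicontinuous under uniform
convergence of Riemannian distances, see~\cite{Ivanov}.

Suppose now that $g$ is defined only on an equiregular bracket generating
distribution $D\subset TM$, and that only curves tangent to $D$ are allowed.
The resulting metric space has an integer Hausdorff dimension $Q$, which
depends only on $D$, and its volume is the $Q$-dimensional spherical
Hausdorff measure. The scale invariant counterpart of~\eqref{eq:gromov} is
\begin{equation}\label{eq:question}
\sys(g)^{Q}\le C(M,D)\,\vol(g).
\end{equation}
Tashiro~\cite{Tashiro} proved this inequality, with Popp's volume, for the
left invariant metrics on compact quotients of Carnot groups. We know of no
earlier result which decides it for general metrics, even on the
three-dimensional Heisenberg nilmanifold. The contact forms of large systolic
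ratio in~\cite{ABHS} concern another quantity, the least period of a Reeb
orbit.

We will show that~\eqref{eq:question} is false whenever $D\ne TM$ and $M$ is
not simply connected. In fact the volume can be made as small as we wish
while the distance function is changed as little as we wish.

The proof goes through the calculus of variations. Lower bounds on Riemannian
volume, starting with the inequality of Besicovitch, use the fact that the
integral of a Jacobian depends only on the boundary values. Thus $|\det|$ is
quasiconvex in the sense of Morrey~\cite{Morrey}. For horizontal derivatives
the situation is different. On the first Heisenberg group, where
$[X,Y]=\partial_t$, an integration by parts gives
\begin{equation}\label{eq:jacobian}
\int (X\psi^1\,Y\psi^2-Y\psi^1\,X\psi^2)=-\int\psi^1\,\partial_t\psi^2
\end{equation}
for compactly supported $\psi$, and the right-hand side need not vanish. On
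$\HH^n$ the special role of the degree $n$ is known from the complex of
Rumin~\cite{Rumin} and from the work of Williams~\cite{Williams} on metric
currents; see also~\cite{FTT} for a div--curl theorem. These works deal with
identities satisfied by minors. They leave room for an \emph{inequality},
that is for some other nonnegative quasiconvex function which vanishes on
degenerate matrices and could take the place of $|\det|$. Our main result,
Theorem~\ref{th:main}, says that no such function exists.

We test quasiconvexity against the conjugates of CR functions which decay at
infinity. Their horizontal differentials are antilinear, and adding an
antilinear term to a complex coordinate lowers the Poisson bracket of its
real and imaginary parts. A maximum principle then brings this bracket to
zero. The idea of pushing a modulus up to one by small holomorphic
perturbations is familiar from the construction of inner
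functions~\cite{Aleksandrov}, and the use of extreme points is familiar from
convex integration~\cite{Kirchheim}. Lemmas~\ref{lemma:rank-one}
and~\ref{lemma:envelope} adapt classical Euclidean facts~\cite{Dacorogna}.

The plan is the following. Sec.~\ref{sec:setting} fixes the notation and
lists the known results that we use. Theorem~\ref{th:main} is proved in
Sec.~\ref{sec:heisenberg}. In Sec.~\ref{sec:relaxation} we turn it into an
approximation result, first on Carnot groups and then on manifolds. In
Sec.~\ref{sec:collapse} we construct the collapsing metrics and draw the
consequences for systoles. Appendix~\ref{sec:app} contains the proofs of
four auxiliary lemmas.

\section{The setting}
\label{sec:setting}

\subsection{Horizontal quasiconvexity}
Let $G$ be a Carnot group with Lie algebra $V_1\oplus\dots\oplus V_s$ and a
scalar product on $V_1$. We write $\delta_\rho$ for the dilations,
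$\pi:G\to V_1$ for the abelianization, $B(x,\rho)$ for the open balls of the
Carnot--Carath\'eodory distance and $B$ for the unit ball centered at the
identity. Integrals are taken with respect to a Haar measure, which is
bi-invariant, and $|E|$ is the measure of $E$. The horizontal differential of
a smooth map $u:G\to\R^N$ is
$$
\nabla u(x)\in\Hom(V_1,\R^N),\qquad
\nabla u(x)v=\frac{d}{d\tau}\Big|_{\tau=0}u(x\exp(\tau v)).
$$
The elements of $\Hom(V_1,\R^N)$ will be called matrices. Their rows are
elements of $V_1^*$. The integer $N\ge1$ is arbitrary.

A locally bounded, upper semicontinuous function $c:\Hom(V_1,\R^N)\to\R$ is
\emph{$G$-quasiconvex} if
\begin{equation}\label{eq:qc}
\int_G\big[c(A+\nabla\psi(x))-c(A)\big]\,dx\ge0
\end{equation}
for every matrix $A$ and every $\psi\in C_c^\infty(G;\R^N)$.

\subsection{The Heisenberg group}
We realize $\HH^n$ as $\C^n\times\R$, with $z_j=x_j+iy_j$ and the product
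$$
(z,t)(z',t')=\Big(z+z',\ t+t'+\frac12\sum_j(x_jy_j'-y_jx_j')\Big).
$$
The first layer has the orthonormal basis
$$
X_j=\partial_{x_j}-\tfrac12y_j\partial_t,\qquad
Y_j=\partial_{y_j}+\tfrac12x_j\partial_t,
$$
with dual basis $dx_j,dy_j$. The \emph{bracket} of two covectors is the
symplectic form
$$
\{\xi,\eta\}=\sum_j\big(\xi(X_j)\eta(Y_j)-\xi(Y_j)\eta(X_j)\big).
$$
A basis $(e_j,e_j')_{j\le n}$ of $V_1^*$ is \emph{symplectic} if
$\{e_j,e_k'\}=\delta_{jk}$ and $\{e_j,e_k\}=\{e_j',e_k'\}=0$.

A matrix has \emph{type} $(m,r)$ if its rows span a space of dimension $m$ on
which the bracket has rank $2r$. It is \emph{isotropic} if $r=0$. An
isotropic matrix has rank at most $n$.

\begin{remark}\label{rem:sharp}
Let $N\ge n$ and let $A^1,\dots,A^N$ be the rows of $A$. The fields
$X_1,\dots,X_n$ generate an abelian subgroup. On each of its cosets the
Jacobian is a null Lagrangian, so by Fubini's theorem the function
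$$
c(A)=\big|\det\big(A^i(X_j)\big)_{i,j\le n}\big|
$$
is $\HH^n$-quasiconvex. It is nonnegative, it vanishes on the matrices of
rank at most $n-1$, and it is not identically zero.
\end{remark}

\subsection{Sub-Riemannian manifolds}
\label{sec:manifolds}
Throughout, $M$ is a closed connected smooth manifold and $D\subset TM$ is a
smooth bracket generating distribution. We assume that $D$ is equiregular:
for each $j$ the brackets of length at most $j$ span a subbundle $D^j$. A
\emph{metric} is a smooth field $g$ of positive definite quadratic forms on
$D$, and $d_g$ is the associated distance. The graded space
$\bigoplus_jD^j_x/D^{j-1}_x$ is the Lie algebra of a Carnot group $G_x$ with
first layer $D_x$. It does not depend on $g$, and it is not abelian if
$D\ne TM$. We set $Q=\sum_jj\dim(D^j/D^{j-1})$. We denote by $\vol_g$ the
$Q$-dimensional spherical Hausdorff measure of $d_g$, and by $\vol(g)$ its
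total mass.

We will use the following known facts.

\begin{itemize}
\item[F1)] \cite{Mitchell,Bellaiche}. Let $Z_1,\dots,Z_k$ be an orthonormal
frame of $D$ near $x$, and let $\hat Z_i$ be the left invariant field on
$G_x$ given by $Z_i(x)$. There is a diffeomorphism $\kappa$ from a
neighborhood of the identity of $G_x$ to a neighborhood of $x$, sending the
identity to $x$, with the following property. If
$\kappa_\rho=\kappa\circ\delta_\rho$ and $\rho\to0$, then
$\rho\,\kappa_\rho^*Z_i\to\hat Z_i$ and
$\rho^{-1}d_g(\kappa_\rho\cdot,\kappa_\rho\cdot)$ tends to the distance of
$G_x$, both uniformly on compact sets.

\item[F2)] \cite{ABB}. Let $\omega$ be a smooth volume and let $\hat\omega_x$
be the Haar measure that it induces on $G_x$. The density of $\vol_g$ with
respect to $\omega$ is the continuous positive function
$2^Q/\hat\omega_x(B^g_x)$, where $B^g_x\subset G_x$ is the unit ball defined
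by $g_x$.

\item[F3)] The measure $\vol_g$ is doubling~\cite{NSW}, as is the Haar
measure of a Carnot group. Hence the Vitali covering theorem, for arbitrary
subsets, and the Lebesgue differentiation theorem
hold~\cite[Chap.~1]{Heinonen}.

\item[F4)] \cite{GromovCC}. The distance $d_g$ is the increasing limit of the
distances of Riemannian metrics which restrict to $g$ on $D$. By Dini's
theorem the convergence is uniform.
\end{itemize}

\section{Quasiconvexity on the Heisenberg group}
\label{sec:heisenberg}

\subsection{The main result}

\begin{theorem}\label{th:main}
Let $c$ be $\HH^n$-quasiconvex. If $c\le0$ on the isotropic matrices, then
$c\le0$ everywhere. In particular a nonnegative $\HH^n$-quasiconvex function
which vanishes on the matrices of rank at most $n$ is identically zero.
\end{theorem}

\begin{proof}
The function $\max(c,0)$ satisfies~\eqref{eq:qc} too. So we may assume that
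$c\ge0$ and that $c$ vanishes on all matrices of type $(m,0)$. Order the
types lexicographically. By Lemma~\ref{lemma:reduction} below, if $r\ge1$ and
$c$ vanishes on the matrices of type smaller than $(m,r)$, then it vanishes
on those of type $(m,r)$. The theorem follows by induction.
\end{proof}

By Remark~\ref{rem:sharp} the rank $n$ cannot be replaced by $n-1$.

The reduction lemma rests on three preliminary results. The first two come
from plane waves and hold also in Euclidean space. The third has no Euclidean
counterpart.

\begin{lemma}\label{lemma:rank-one}
Let $G$ be a Carnot group. A $G$-quasiconvex function is convex on every line
whose direction has rank one, and it is locally Lipschitz.
\end{lemma}
\begin{proof}
The proof is in Sec.~\ref{sec:proof-rank-one}.
\end{proof}

\begin{lemma}\label{lemma:shear}
Let $c$ be $G$-quasiconvex and zero on the matrices of rank less than $m$.
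Let $P\subset\R^N$ be a subspace of dimension less than $m$ which contains
the range of a matrix $A_0$. Then for all $e\in V_1^*$, $v\in\R^N$ and
$w\in P$,
$$
c\big(A_0+(v+w)\otimes e\big)=c(A_0+v\otimes e).
$$
\end{lemma}
\begin{proof}
The function $\varphi(v)=c(A_0+v\otimes e)$ is convex on $\R^N$ by
Lemma~\ref{lemma:rank-one}, and it vanishes on $P$. For $0<s<1$,
$$
\varphi(v+w)\le s\,\varphi(v/s)+(1-s)\,\varphi\big(w/(1-s)\big)
=s\,\varphi(v/s).
$$
Letting $s\to1$ we get $\varphi(v+w)\le\varphi(v)$. The opposite inequality
follows on replacing $(v,w)$ by $(v+w,-w)$.
\end{proof}

For $j=1,\dots,n$ define on $\HH^n$ the function
\begin{equation}\label{eq:nu}
\nu_j(z,t)=-2(n+2)\,z_j\,\big(1+|z|^2-4it\big)^{-n-3}.
\end{equation}

\begin{lemma}\label{lemma:cr}
The functions $\nu_j$ are continuous, bounded and integrable. Let $c$ be
$\HH^n$-quasiconvex, let $(e_j,e_j')$ be a symplectic basis and put
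$$
\theta(x)=\sum_{j=1}^n\nu_j(x)\,(e_j-ie_j').
$$
Then for every matrix $A$ and all $a,b\in\R^N$,
\begin{equation}\label{eq:cr}
\int_{\HH^n}\Big[c\big(A+a\otimes\re\theta(x)+b\otimes\im\theta(x)\big)
-c(A)\Big]\,dx\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla t=\frac12\sum_j(x_j\,dy_j-y_j\,dx_j)$, and therefore
$$
\nabla\big(|z|^2-4it\big)=2\sum_jz_j\,(dx_j-i\,dy_j).
$$
Hence the function $u=(1+|z|^2-4it)^{-n-2}$ satisfies
\begin{equation}\label{eq:antilinear}
\nabla u=\sum_j\nu_j\,(dx_j-i\,dy_j).
\end{equation}
Let $\|x\|$ be the distance from $x=(z,t)$ to the identity. Then
$|1+|z|^2-4it|$ is comparable to $(1+\|x\|)^2$. So $|u|$ and $|\nu_j|$ are
bounded by a multiple of $(1+\|x\|)^{-2n-4}$. This is integrable, because
balls of radius $R$ have measure proportional to $R^{2n+2}$.

Let $S$ be the real linear map of $\C^n$ with $dx_j\circ S=e_j$ and
$dy_j\circ S=e_j'$. It is symplectic, so $\tilde S(z,t)=(Sz,t)$ is a measure
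preserving automorphism of $\HH^n$. By~\eqref{eq:antilinear} the function
$\tilde u=u\circ\tilde S$ satisfies $\nabla\tilde u=\theta\circ\tilde S$.

Take $\chi\in C_c^\infty(\HH^n)$ equal to $1$ near the identity, and
apply~\eqref{eq:qc} to
$$
\psi_R=(\chi\circ\delta_{1/R})\,\big(a\re\tilde u+b\im\tilde u\big),
\qquad R\ge1.
$$
We have $|\nabla\psi_R|\le C(|\tilde u|+|\nabla\tilde u|)$ with $C$
independent of $R$, and the right-hand side is bounded and integrable. Since
$c$ is locally Lipschitz, we can let $R\to\infty$ by dominated convergence.
This gives~\eqref{eq:cr} with $\theta\circ\tilde S$ in place of $\theta$, and
a change of variables concludes.
\end{proof}

\subsection{Reduction of the type}

\begin{lemma}\label{lemma:reduction}
Let $c\ge0$ be $\HH^n$-quasiconvex and let $r\ge1$. Assume that $c$ vanishes
on the matrices of rank less than $m$ and on those of type $(m,r-1)$. Then
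$c$ vanishes on the matrices of type $(m,r)$.
\end{lemma}

\begin{proof}
Let $A$ have type $(m,r)$ and put $q=m-r$. By the normal form for subspaces
of a symplectic space, $r\le q\le n$ and there is a symplectic basis such
that the row space of $A$ is spanned by $e_1,\dots,e_q,e_1',\dots,e_r'$. Thus
$$
A=a\otimes e_1+b\otimes e_1'+A',\qquad
A'=\sum_{j=2}^qa_j\otimes e_j+\sum_{j=2}^rb_j\otimes e_j',
$$
for $m$ vectors $a,b,a_j,b_j$ of $\R^N$. For a complex covector $\zeta$ let
$$
\Psi(\zeta)=c\big(a\otimes\re\zeta+b\otimes\im\zeta+A'\big).
$$

Fix $j$ with $2\le j\le q$. Apply Lemma~\ref{lemma:shear} with $e=e_j$,
$v=a_j$, and $P$ the span of the other $m-1$ vectors. Since $a,b\in P$, we
obtain
\begin{equation}\label{eq:invariance}
\Psi(\zeta+\beta e_j)=\Psi(\zeta)
\qquad\text{for all $\zeta$, all $\beta\in\C$ and $2\le j\le q$.}
\end{equation}

Let $I=\{1\}\cup\{q+1,\dots,n\}$. For $\mu\in\C^I$ define
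$$
\zeta_\mu=e_1+ie_1'+\sum_{j\in I}\mu_j\,(e_j-ie_j'),\qquad
\Phi(\mu)=\Psi(\zeta_\mu).
$$
Then $\Phi\ge0$ and $\Phi(0)=c(A)$. We will show that $\Phi$ vanishes on the
unit sphere of $\C^I$ and obeys a maximum principle.

A direct computation gives
$$
\{\re\zeta_\mu,\im\zeta_\mu\}=1-|\mu|^2 .
$$
Moreover $\re\zeta_\mu$ and $\im\zeta_\mu$ have zero bracket with $e_j$ and
$e_j'$ for $2\le j\le q$. Hence, if $|\mu|=1$, the bracket has rank $2(r-1)$
on the span of the $m$ covectors
$$
\re\zeta_\mu,\ \im\zeta_\mu,\ e_2,\dots,e_q,\ e_2',\dots,e_r'.
$$
This span contains the rows of
$a\otimes\re\zeta_\mu+b\otimes\im\zeta_\mu+A'$. So this matrix has rank less
than $m$ or type $(m,r-1)$, and
\begin{equation}\label{eq:sphere}
\Phi(\mu)=0\qquad\text{if }|\mu|=1 .
\end{equation}

Next let $\lambda\ge1$ and $s\in\R$. If we replace $(e_j,e_j')$ by
$(\lambda e_j,\lambda^{-1}e_j')$ for $2\le j\le q$, the basis remains
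symplectic. We apply Lemma~\ref{lemma:cr} with this basis and with the
vectors $sa$, $sb$. The terms $s\lambda\nu_je_j$ can be dropped
by~\eqref{eq:invariance}. Writing $\nu=(\nu_j)_{j\in I}$, we find
$$
\int_{\HH^n}\Big[\Psi\Big(\zeta_{\mu+s\nu(x)}
-\frac{is}{\lambda}\sum_{j=2}^q\nu_j(x)\,e_j'\Big)-\Psi(\zeta_\mu)\Big]\,dx
\ge0 .
$$
As $c$ is locally Lipschitz, the integrand is bounded by $C\sum_j|\nu_j(x)|$
with $C$ independent of $\lambda$. Letting $\lambda\to\infty$ gives
\begin{equation}\label{eq:submean}
\int_{\HH^n}\big[\Phi(\mu+s\nu(x))-\Phi(\mu)\big]\,dx\ge0,
\qquad\mu\in\C^I,\ s\in\R .
\end{equation}

Among the points where $\Phi$ attains its maximum over the closed unit ball,
let $\mu$ be one of largest norm. Suppose that $|\mu|<1$. Since $\nu$ is
bounded, there is $s>0$ such that $\mu\pm s\nu(x)$ lies in the ball for every
$x$. For either sign the integrand in~\eqref{eq:submean} is then continuous
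and nonpositive, so it vanishes identically. Thus all the points
$\mu\pm s\nu(x)$ are maximum points. If $\nu(x)\ne0$, one of these two has
larger norm than $\mu$, which is a contradiction. Hence $|\mu|=1$,
and~\eqref{eq:sphere} gives $0\le c(A)=\Phi(0)\le\Phi(\mu)=0$.
\end{proof}

\section{Relaxation}
\label{sec:relaxation}

\subsection{Carnot groups}
For a continuous function $f\ge0$ on $\Hom(V_1,\R^N)$ define its envelope
$$
f^G(A)=\inf_{\psi\in C_c^\infty(B;\R^N)}\ \frac1{|B|}
\int_Bf(A+\nabla\psi(x))\,dx .
$$
Clearly $0\le f^G\le f$.

\begin{theorem}\label{th:relax}
Let $f\ge0$ be continuous. Then $f^G\equiv0$ in each of the following cases:
\begin{itemize}
\item[(i)] $G$ is a non-abelian Carnot group and $f$ vanishes on the matrices
which are not injective;
\item[(ii)] $G=\HH^n$ and $f$ vanishes on the isotropic matrices.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma~\ref{lemma:envelope} below, $f^G$ is $G$-quasiconvex. So (ii)
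follows from Theorem~\ref{th:main}.

In case (i) choose a nonzero linear form $\ell$ on $V_2$. The alternating
form $\ell([\cdot,\cdot])$ on $V_1$ is nonzero, of rank $2n$ say. Dividing by
its kernel gives a surjection $p_1$ of $V_1$ onto the first layer of $\HH^n$
such that $[p_1v,p_1w]=\ell([v,w])\,\partial_t$. Extend $p_1$ by
$\ell(\cdot)\,\partial_t$ on $V_2$ and by zero on the higher layers. This is
a homomorphism of Lie algebras, and it integrates to a homomorphism
$p:G\to\HH^n$.

Let $V'$ be a complement of $\ker p_1$ in $V_1$. Any matrix can be written as
$A_0+A_1p_1$ with $A_0=0$ on $V'$. Fix $A_0$. By Lemma~\ref{lemma:quotient}
below, the function $A_1\mapsto f^G(A_0+A_1p_1)$ is $\HH^n$-quasiconvex. If
$A_1$ has rank at most $n$, then $A_0+A_1p_1$ is not injective on $V'$, so
this function vanishes at $A_1$. By Theorem~\ref{th:main} it vanishes for
every $A_1$.
\end{proof}

\begin{lemma}\label{lemma:envelope}
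For every Carnot group $G$ and every continuous $f\ge0$, the function $f^G$
is $G$-quasiconvex.
\end{lemma}
\begin{proof}
The proof is in Sec.~\ref{sec:proof-envelope}.
\end{proof}

\begin{lemma}\label{lemma:quotient}
Let $p:G\to\HH^n$ be a homomorphism whose differential maps the first layer
to the first layer, and let $p_1$ be the induced map of first layers. If $c$
is $G$-quasiconvex, then $A_1\mapsto c(A_0+A_1p_1)$ is $\HH^n$-quasiconvex
for every $A_0$.
\end{lemma}
\begin{proof}
The proof is in Sec.~\ref{sec:proof-quotient}.
\end{proof}

\subsection{Manifolds}
Let $(M,D,g)$ be as in Sec.~\ref{sec:manifolds}. For a smooth map
$F:M\to\R^N$ we write $\nabla F=dF|_D$, and $|\nabla F|$ is its operator norm
with respect to $g$.

Suppose that $\dim M=2n+1$ and $D=\ker\alpha$ for a contact form $\alpha$.
The metric $g$ is \emph{compatible} with $\alpha$ if $g(v)=d\alpha(v,Jv)$ for
a smooth complex structure $J$ on $D$ which preserves $d\alpha$. In this case
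every $G_x$, with its metric, is isomorphic to $\HH^n$. Up to a sign the
bracket on $D_x^*$ is the symplectic form dual to $d\alpha$. So it makes
sense to speak of the isotropic elements of $\Hom(D_x,\R^N)$.

\begin{proposition}\label{prop:approx}
Let $f\ge0$ be a continuous function on the bundle $\Hom(D,\R^N)$. Assume one
of the following:
\begin{itemize}
\item[(i)] $D\ne TM$ and $f$ vanishes on the maps which are not injective;
\item[(ii)] $g$ is compatible with a contact form and $f$ vanishes on the
isotropic maps.
\end{itemize}
Let $E:M\to\R^N$ be smooth and let $\eta>0$. Then there is a constant $K$
with the following property. For every closed set $Z\subset M$ of measure
zero there is a smooth map $F:M\to\R^N$, equal to $E$ near $Z$, such that
$$
\sup|F-E|\le\eta,\qquad\sup|\nabla F|\le K,\qquad
\int_Mf(\nabla F)\,d\vol_g\le\eta .
$$
\end{proposition}

\begin{proof}
Let $\eps>0$. For each $x\in M$, Theorem~\ref{th:relax} applied in $G_x$
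gives $\psi_x\in C_c^\infty(B;\R^N)$ such that
$$
\frac1{|B|}\int_Bf\big(\nabla E(x)+\nabla\psi_x(w)\big)\,dw<\eps .
$$
Let $M_K$ be the set of the points $x$ with
$\sup_w|\nabla E(x)+\nabla\psi_x(w)|<K$. These sets increase to $M$. So we
can fix $K>\sup|\nabla E|$ such that $M_K$ has outer measure greater than
$\vol(g)-\eps$. This choice does not involve $Z$.

Let $x\in M_K\setminus Z$ and let $\kappa_\rho$ be as in F1). For small
$\rho$ the map
$$
\psi_{x,\rho}=\rho\,\psi_x\circ\kappa_\rho^{-1}
$$
is compactly supported in the ball $B(x,\rho)$ of $M$, and we extend it by
zero. At the point $\kappa_\rho(w)$ we have
$$
Z_i(E+\psi_{x,\rho})=Z_iE(\kappa_\rho(w))
+(\rho\,\kappa_\rho^*Z_i)\psi_x(w).
$$
As $\rho\to0$ this tends to $Z_iE(x)+\hat Z_i\psi_x(w)$, uniformly for $w$ in
compact sets. By F1) the set $\kappa_\rho^{-1}(B(x,\rho))$ lies between two
balls centered at the identity whose radii tend to $1$. By F2) the density of
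$\rho^{-Q}\kappa_\rho^*\vol_g$ tends to a positive constant, uniformly on
compact sets. Therefore, for all small $\rho$,
$$
\int_{B(x,\rho)}f\big(\nabla(E+\psi_{x,\rho})\big)\,d\vol_g
\le\eps\,\vol_g(B(x,\rho)).
$$
For small $\rho$ we also have $|\psi_{x,\rho}|\le\eta$ and
$|\nabla(E+\psi_{x,\rho})|\le K$, and the closed ball $\overline B(x,\rho)$
does not meet $Z$. We discard the countably many radii for which the sphere
has positive measure.

By the Vitali theorem there are finitely many disjoint balls
$\overline B(x_l,\rho_l)$ of this kind whose union has measure greater than
$\vol(g)-2\eps$. Put $F=E+\sum_l\psi_{x_l,\rho_l}$. Then
$$
\int_Mf(\nabla F)\,d\vol_g\le\eps\vol(g)+2\eps\sup_Mf(\nabla E),
$$
which is at most $\eta$ if $\eps$ was chosen small enough.
\end{proof}

\begin{remark}
The constant $K$ depends on $\eta$, and $f(\nabla F)$ is small only in the
mean. We prove neither a gradient bound independent of $\eta$ nor a pointwise
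bound on $f(\nabla F)$. Neither is needed below.
\end{remark}

\section{Collapse of the volume}
\label{sec:collapse}

\subsection{General distributions}
Let $h$ be a positive semidefinite quadratic form on $D_x$. We denote by
$\sigma_+(h)$ and $\sigma_-(h)$ the maximum and the minimum of $\sqrt{h(v)}$
over the vectors with $g(v)=1$. For $A\in\Hom(D_x,\R^N)$ we let $h_A$ be the
form $h_A(v)=|Av|^2$.

\begin{theorem}\label{th:collapse}
Let $M$ be a closed connected manifold, let $D\ne TM$ be an equiregular
bracket generating distribution, and let $g$ be a metric on $D$. For every
$\eps>0$ there is a smooth metric $g'$ on $D$ such that
$$
\sup_{M\times M}|d_{g'}-d_g|\le\eps,\qquad\vol(g')\le\eps .
$$
\end{theorem}

\begin{proof}
The function $\Theta(h)=\sigma_+(h)^{Q-1}\sigma_-(h)$ is continuous, and
$\Theta(h_A)=0$ if $A$ is not injective. Apply Lemma~\ref{lemma:metric} below
with this $\Theta$ and with $\Lambda\equiv1$, and take $g'=h$. By
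Lemma~\ref{lemma:density} below we have $\vol(g')\le2^{Q+1}\eps$. Since
$\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{lemma}\label{lemma:density}
For every metric $h$ on $D$,
$$
\vol(h)\le2^{Q+1}\int_M\sigma_+(h)^{Q-1}\sigma_-(h)\,d\vol_g .
$$
\end{lemma}
\begin{proof}
The proof is in Sec.~\ref{sec:proof-density}.
\end{proof}

The next lemma leaves some freedom to enlarge the metric. This will be used
in the contact case.

\begin{lemma}\label{lemma:metric}
Let $\Theta\ge0$ be a continuous function on the bundle of positive
semidefinite forms on $D$. Assume that $f(A)=\Theta(h_A)$ satisfies
\textup{(i)} or \textup{(ii)} of Proposition~\ref{prop:approx} for every $N$.
Let $\Lambda\ge1$ be a continuous function on the bundle of positive definite
forms, and let $\eps>0$. Then there is a metric $h$ with
$$
\int_M\Theta(h)\,d\vol_g\le\eps
$$
and a number $\eta\in(0,1)$ such that $\sup|d_{g'}-d_g|\le\eps$ for every
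metric $g'$ which satisfies
\begin{equation}\label{eq:freedom}
h\le g'\le\Lambda(h)\,h\quad\text{on }M,\qquad
g'\le(1+\eta)^2g\quad\text{on }\{h=g\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta\in(0,1)$, to be fixed at the end. We first choose a smooth map
$E=(E_1,\dots,E_N)$ such that
\begin{equation}\label{eq:E}
|\nabla E_i|\le1,\qquad\max_i|E_i(x)-E_i(y)|\ge d_g(x,y)-\eta
\end{equation}
for all $x,y$. By F4) there is a Riemannian extension of $g$ whose distance
is uniformly close to $d_g$. Take its distance functions from the points of a
sufficiently dense finite set. They can be approximated uniformly by smooth
functions with Riemannian gradient at most $1$, see~\cite{GreeneWu}. These
smooth functions satisfy~\eqref{eq:E}.

Let $K$ be given by Proposition~\ref{prop:approx} for $f$, $E$ and $\eta$. By
uniform continuity there is $\tau\in(0,1]$ such that
$$
\Theta(h_A+\tau g)\le f(A)+\eta\qquad\text{whenever }|A|\le K .
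$$
The forms $h$ with $\tau g\le h\le(K^2+1)g$ make up a compact set. Choose
$L\ge1$ such that $\Lambda(h)\,h\le L^2g$ and $\Theta(h)\le L$ on this set.

Let $\mathcal N\subset M$ be a finite set which is $\eta/L$-dense for $d_g$.
Join each pair of its points by a minimizing geodesic of $g$, and let $Z$ be
the union of $\mathcal N$ and of these geodesics. It is a closed set of
measure zero. Let $F$ be given by Proposition~\ref{prop:approx} for this $Z$.
Choose a smooth function $\chi:M\to[0,1]$, equal to $1$ on $Z$, whose support
has measure at most $\eta/L$ and lies in an open set where $F=E$. Define
$$
h=\chi\,g+(1-\chi)\,\big(h_{\nabla F}+\tau g\big).
$$
Then $h$ is smooth, $\tau g\le h\le(K^2+1)g$, and $h=g$ on $Z$. Moreover
\begin{equation}\label{eq:theta-small}
\int_M\Theta(h)\,d\vol_g\le\int_M\big(f(\nabla F)+\eta\big)\,d\vol_g+\eta
\le\big(2+\vol(g)\big)\eta .
\end{equation}

Let $g'$ satisfy~\eqref{eq:freedom}. For $v\in D$ we have
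$dF_i(v)^2\le h_{\nabla F}(v)$ everywhere, and $dF_i(v)^2\le g(v)$ where
$\chi>0$. Hence $dF_i(v)^2\le h(v)\le g'(v)$, so each $F_i$ is $1$-Lipschitz
for $d_{g'}$. By~\eqref{eq:E},
\begin{equation}\label{eq:lower}
d_{g'}(x,y)\ge\max_i|F_i(x)-F_i(y)|\ge d_g(x,y)-3\eta .
\end{equation}

For the upper bound take $x',y'\in\mathcal N$ within $d_g$-distance $\eta/L$
of $x$ and $y$. Since $g'\le L^2g$, both $d_{g'}(x,x')$ and $d_{g'}(y,y')$
are at most $\eta$. Going from $x'$ to $y'$ along $Z$ we obtain
\begin{equation}\label{eq:upper}
d_{g'}(x,y)\le2\eta+(1+\eta)\big(d_g(x,y)+2\eta\big).
\end{equation}
The lemma follows from~\eqref{eq:theta-small}, \eqref{eq:lower}
and~\eqref{eq:upper} if $\eta$ is small in terms of $\eps$, $\vol(g)$ and the
diameter of $d_g$.
\end{proof}

\begin{remark}
Theorem~\ref{th:collapse} holds also for the ordinary Hausdorff measure,
which is at most the spherical one, and for Popp's measure. The latter is
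built from the norms induced on $D^j/D^{j-1}$ by the bracket maps
$D^{\otimes j}\to D^j/D^{j-1}$. When $g$ is replaced by $h$, the $j$-th norm
is multiplied by at most $\sigma_+^j$, and the volume element of $D$ by at
most $\sigma_+^{\operatorname{rank}D-1}\sigma_-$. So Popp's density is
multiplied by at most $\sigma_+^{Q-1}\sigma_-$.
\end{remark}

\subsection{Contact forms}
On a contact manifold it is natural to admit only the metrics which are
compatible with a contact form, and to use the contact volume. In dimension
five and more this is a real restriction. Here we need the isotropic form of
Theorem~\ref{th:main}.

\begin{theorem}\label{th:contact}
Let $\alpha$ be a contact form on a closed connected manifold $M$ of
dimension $2n+1\ge3$, oriented by $\alpha\wedge(d\alpha)^n$. Let $g$ be
compatible with $\alpha$. For every $\eps>0$ there are a contact form
$\alpha'$, which is a positive multiple of $\alpha$, and a metric $g'$
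compatible with $\alpha'$ such that
$$
\sup_{M\times M}|d_{g'}-d_g|\le\eps,\qquad
\int_M\alpha'\wedge(d\alpha')^n\le\eps .
$$
\end{theorem}

\begin{proof}
Let $h$ be a positive semidefinite form on $D_x$, regarded as a symmetric
bilinear form. Define an endomorphism $T_h$ of $D_x$ by
$$
d\alpha(v,T_hw)=h(v,w),
$$
and let $\lambda_+(h)$ be its spectral radius. It is continuous in $h$.

Suppose that $A$ is isotropic, with rows $A^i$, and let
$d\alpha(\cdot,w_i)=A^i$. Then $T_{h_A}=\sum_iw_i\otimes A^i$. Isotropy means
that $A^j(w_i)=0$ for all $i,j$. So $T_{h_A}^2=0$ and $\lambda_+(h_A)=0$.

Suppose now that $h$ is positive definite. Since
$h(v,T_hw)=d\alpha(T_hw,T_hv)$, the invertible map $T_h$ is antisymmetric for
$h$. Let $|T_h|=(-T_h^2)^{1/2}$. Its largest eigenvalue is $\lambda_+(h)$,
and we call $\lambda_-(h)>0$ the smallest one. The map $J_h=T_h|T_h|^{-1}$ is
a complex structure which depends smoothly on $h$. The form
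$$
\bar h(v,w)=d\alpha(v,J_hw)=h\big(v,|T_h|^{-1}w\big)
$$
is symmetric and positive, so $J_h$ preserves $d\alpha$. Moreover
\begin{equation}\label{eq:polar}
h\le\lambda_+(h)\,\bar h\le\frac{\lambda_+(h)}{\lambda_-(h)}\,h .
\end{equation}
If $h=g$, then $T_h=J$, $\lambda_\pm(h)=1$ and $\bar h=g$.

Apply Lemma~\ref{lemma:metric} with $\Theta=\lambda_+^{n+1}$ and
$\Lambda=2\lambda_+/\lambda_-$, and let $h$ and $\eta$ be the result. Choose
a smooth function $\lambda$ on $M$ with
$\lambda_+(h)\le\lambda\le(1+\eta)\lambda_+(h)$, and put
$$
\alpha'=\lambda\alpha,\qquad g'=\lambda\bar h .
$$
On $D$ we have $d\alpha'=\lambda\,d\alpha$, so $g'$ is compatible with
$\alpha'$. By~\eqref{eq:polar} it satisfies~\eqref{eq:freedom}, which gives
the bound on the distances. Finally, by F2),
$$
\int_M\alpha'\wedge(d\alpha')^n=\int_M\lambda^{n+1}\,\alpha\wedge(d\alpha)^n
\le C\int_M\Theta(h)\,d\vol_g\le C\eps,
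$$
where $C$ depends only on $\alpha$ and $g$. Since $\eps$ is arbitrary, the
theorem follows.
\end{proof}

\subsection{Systoles and widths}
Let $\sys(g)$ be the infimum of the lengths of the non-contractible loops
tangent to $D$.

\begin{corollary}\label{cor:systole}
Let $M$ be a closed connected manifold which is not simply connected, and let
$D\ne TM$ be an equiregular bracket generating distribution. Then
$$
\sup_g\ \frac{\sys(g)^Q}{\vol(g)}=\infty,
$$
where $g$ ranges over the smooth metrics on $D$. If $D$ is the kernel of a
contact form, the same holds for the ratio
$\sys(g)^{2n+2}\big/\int_M|\alpha\wedge(d\alpha)^n|$, where $\alpha$ ranges
over the contact forms of $D$ and $g$ over the metrics compatible with
$\alpha$.
\end{corollary}

\begin{proof}
Fix a metric $g$, compatible with a contact form in the second case. Let $g'$
be given by Theorem~\ref{th:collapse} or by Theorem~\ref{th:contact}. By
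compactness there is $\eps_0>0$ such that every set of $d_g$-diameter at most
$\eps_0$ lies in a simply connected open set. In particular $\sys(g)>0$.
Assume that $2(\sqrt\eps+\eps)\le\eps_0$.

Consider a non-contractible loop of $g'$-length $\ell$. Cut it into at most
$\ell/\sqrt\eps+1$ arcs of $g'$-length at most $\sqrt\eps$, and replace each
arc by a minimizing geodesic of $g$ with the same endpoints. An arc and its
replacement together have $d_g$-diameter at most $\eps_0$, so the homotopy
class does not change. The $g$-length of each geodesic exceeds the
$g'$-length of the corresponding arc by at most $\eps$. Hence
$\sys(g)\le\ell(1+\sqrt\eps)+\eps$, and so
$$
\sys(g')\ge\frac{\sys(g)-\eps}{1+\sqrt\eps}.
$$
The volume of $g'$ is at most $\eps$, and it remains to let $\eps\to0$.
\end{proof}

\begin{remark}
The Urysohn widths of $(M,d_g)$ and $(M,d_{g'})$ differ by at most $\eps$,
and the width in dimension $\dim M-1$ is positive. So the width inequality
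of~\cite{Guth} has no counterpart for $D\ne TM$ either, whatever the topology
of $M$. Corollary~\ref{cor:systole} applies in particular to the compact
quotients of non-abelian Carnot groups. It shows that left invariance cannot
be dropped from the theorem of~\cite{Tashiro}.
\end{remark}

\appendix
\section{Proofs of auxiliary lemmas}
\label{sec:app}

\subsection{Proof of Lemma~\ref{lemma:rank-one}}
\label{sec:proof-rank-one}
\begin{proof}
Let $A=sA_1+(1-s)A_0$ with $0<s<1$ and $A_1-A_0=a\otimes\xi$, and let
$\eps>0$. Consider the $1$-periodic function equal to $1-s$ on $[0,s)$ and to
$-s$ on $[s,1)$. It has mean zero. Mollify it, changing it on a set of
measure at most $\eps$ in each period, and let $\gamma$ be a primitive of the
result. Then $\gamma$ is smooth and periodic, and $|\gamma'|\le1$.

Take $\chi\in C_c^\infty(B;[0,1])$ equal to $1$ outside a subset of $B$ of
measure $\eps$. For $\rho>0$ and $\tau\in[0,1]$ put
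$$
\psi_\tau(x)=\rho\,\chi(x)\,\gamma\big(\rho^{-1}\xi(\pi x)+\tau\big)\,a .
$$
Choose $\rho$ so small that $\rho\sup|\gamma|\sup|\nabla\chi|\le1$. Then
$\nabla\psi_\tau$ is bounded independently of $\eps$. Where $\chi=1$ it
equals $\gamma'(\rho^{-1}\xi(\pi x)+\tau)\,a\otimes\xi$.
Write~\eqref{eq:qc} for $\psi_\tau$ and integrate over $\tau\in[0,1]$. Since
$c$ is locally bounded, we get
$$
0\le|B|\,\big(s\,c(A_1)+(1-s)\,c(A_0)-c(A)\big)+O(\eps).
$$
This proves the convexity. In particular $c$ is finite and convex in each
entry of the matrix separately. Such a function is locally
Lipschitz~\cite[Chap.~2]{Dacorogna}.
\end{proof}

\subsection{Proof of Lemma~\ref{lemma:envelope}}
\label{sec:proof-envelope}
\begin{proof}
The function $c=f^G$ is an infimum of continuous functions, so it is upper
semicontinuous. It is locally bounded because $0\le c\le f$. Replacing $\psi$
by $R^{-1}\psi\circ\delta_R$ multiplies the integral in~\eqref{eq:qc} by a
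positive constant. So it is enough to consider $\psi\in C_c^\infty(B;\R^N)$.

Put $A(x)=A+\nabla\psi(x)$ and let $\eps>0$. For $x\in B$ choose
$\psi_x\in C_c^\infty(B;\R^N)$ with
$$
\frac1{|B|}\int_Bf\big(A(x)+\nabla\psi_x(w)\big)\,dw<c(A(x))+\eps,
$$
and let $\psi_{x,\rho}(y)=\rho\,\psi_x(\delta_{1/\rho}(x^{-1}y))$. Suppose
that $x$ is a Lebesgue point of the bounded Borel function $c(A(\cdot))$. By
the continuity of $f$ and of $A(\cdot)$ we have, for all small $\rho$,
$$
\int_{B(x,\rho)}f\big(A(y)+\nabla\psi_{x,\rho}(y)\big)\,dy
\le\int_{B(x,\rho)}\big(c(A(y))+2\eps\big)\,dy .
$$
By the Vitali theorem there are finitely many disjoint balls
$B(x_l,\rho_l)\subset B$ of this kind which cover $B$ up to a set of measure
$\eps$. The map $\psi+\sum_l\psi_{x_l,\rho_l}$ is admissible in the
definition of $c(A)$. Hence
$$
|B|\,c(A)\le\int_Bc(A(y))\,dy+2\eps|B|+\eps\sup_{y\in B}f(A(y)).
$$
Letting $\eps\to0$ gives~\eqref{eq:qc}.
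\end{proof}

\subsection{Proof of Lemma~\ref{lemma:quotient}}
\label{sec:proof-quotient}
\begin{proof}
By Lemma~\ref{lemma:rank-one} the function $c$ is continuous. Let
$A=A_0+A_1p_1$, let $\psi\in C_c^\infty(\HH^n;\R^N)$, and let
$\chi\in C_c^\infty(B;[0,1])$, where $B$ is the unit ball of $G$. For
$y\in\HH^n$ and $\rho>0$ apply~\eqref{eq:qc} on $G$ to the map
$$
x\mapsto\rho\,\chi(x)\,\psi\big(\delta_{1/\rho}(y\,p(x))\big).
$$
With $w=\delta_{1/\rho}(y\,p(x))$, its horizontal differential is
$$
\chi(x)\,\nabla\psi(w)\,p_1+\rho\,\psi(w)\otimes\nabla\chi(x).
$$
The integrand in~\eqref{eq:qc} is bounded and compactly supported in $(x,y)$.
Integrate it in $y$, and for fixed $x$ change variables from $y$ to $w$. The
Jacobian is a constant which depends only on $\rho$. We obtain
$$
\int_G\int_{\HH^n}\Big[c\big(A+\chi(x)\nabla\psi(w)\,p_1
+\rho\,\psi(w)\otimes\nabla\chi(x)\big)-c(A)\Big]\,dw\,dx\ge0 .
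$$
Let first $\rho\to0$, and then let $\chi$ increase to the indicator function
of $B$. By dominated convergence,
$$
\int_{\HH^n}\big[c(A+\nabla\psi(w)\,p_1)-c(A)\big]\,dw\ge0,
$$
which is the claim.
\end{proof}

\subsection{Proof of Lemma~\ref{lemma:density}}
\label{sec:proof-density}
\begin{proof}
By F2) the density of $\vol_h$ with respect to $\vol_g$ at $x$ is
$|B_x^g|/|B_x^h|$, for any Haar measure of $G_x$. Write
$\sigma_\pm=\sigma_\pm(h_x)$, and choose $v\in D_x$ with $g(v)=1$ and
$h(v)=\sigma_-^2$. Let $B'\subset G_x$ be the open ball of radius
$1/(2\sigma_+)$ for $g_x$, centered at the identity. By the triangle
inequality,
$$
\exp(\tau v)\,B'\subset B_x^h\qquad\text{for }|\tau|\le\frac1{2\sigma_-}.
$$
Among these sets, those with $\tau\in\sigma_+^{-1}\mathbb Z$ are pairwise
disjoint, because their images under $\pi$ are. There are at least
$\sigma_+/(2\sigma_-)$ of them, and each has measure
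$(2\sigma_+)^{-Q}|B_x^g|$. Therefore
$$
\frac{|B_x^g|}{|B_x^h|}\le2^{Q+1}\sigma_+^{Q-1}\sigma_- ,
$$
and the lemma follows by integration.
\end{proof}

\end{document}
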